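\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\St}{\mathcal{A}}
\newcommand{\hq}{/\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\gr}{gr}

\title[The growth rate of torsion]{The growth rate of torsion in homotopy groups via loop space homology}
\author{Claude}
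\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55Q52; Secondary 55P35, 55P42, 57T05}
\keywords{Local hyperbolicity, torsion in homotopy groups, loop space homology}

\begin{document}

\begin{abstract}
For every simply connected finite $CW$-complex and every prime $p$, we determine the exponential growth rate of the number of $p$-torsion summands in the homotopy groups. The rate exists as a limit, equals that of the mod $p$ loop space homology, and is already attained by summands of bounded order. This is a torsion counterpart to the asymptotic formula of F\'elix, Halperin and Thomas, and gives an answer to their question about the regularity of torsion. It also yields a homological condition which is necessary and sufficient for $p$-hyperbolicity.
\end{abstract}

\maketitle

\section{Introduction}

The homotopy groups of a simply connected finite $CW$-complex $X$ are finite sums of cyclic groups, so one may try to count the summands of each kind which have appeared by dimension $n$. For infinite cyclic summands the asymptotics are known. F\'elix, Halperin and Thomas \cite{FHT} proved that, if there are infinitely many of them, then
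$$\rank \bigoplus_{i=n+2}^{n+\dim X} \pi_i(X) = e^{(\alpha_0+o(1))n}$$
for a constant $\alpha_0>0$. They asked whether the torsion subgroups also have regularity properties, and the question is taken up in \cite[Question 1.8]{HW} and \cite[Question 1.1]{BH}. In this paper we prove an asymptotic formula for the torsion which holds for every such $X$ and at every prime.

\begin{definition} Fix a prime $p$. For a finitely generated abelian group or $\Z_{(p)}$-module $M$, and $R \in \mathbb{N} \cup \{\infty\}$, let $t_R(M)$ be the number of summands $\Z/p^r$ with $1 \leq r \leq R$ in a cyclic decomposition of $M$. Set
$$T_R(n) = \sum_{i \leq n} t_R(\pi_i(X)).$$
Following Huang and Wu \cite{HW}, we call $X$ \emph{$p$-hyperbolic} if $\liminf_n \frac{1}{n}\ln T_\infty(n)>0$. Following Boyde \cite{Boy2}, we call $X$ \emph{$p$-hyperbolic concentrated in exponents $1, \dots, R$} if the same is true of $T_R$. \end{definition}

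\begin{definition} The growth rate of the mod $p$ loop space homology of $X$ is
$$\alpha_p(X) = \limsup_n \frac{1}{n} \ln \sum_{i \leq n} \dim H_i(\Omega X;\Fp).$$ \end{definition}

This number is finite (Corollary \ref{lowerA}). Write $\cat(X)$ for the Lusternik--Schnirelmann category, normalized so that spheres have category $1$. Our main result is as follows.

\begin{theorem} \label{Main} Let $X$ be a simply connected finite $CW$-complex, let $p$ be any prime, and let $\alpha=\alpha_p(X)$. Then
$$\lim_{n \to \infty} \frac{\ln(1+T_\infty(n))}{n} = \alpha.$$
If $\alpha>0$, then there exist $R \in \mathbb{N}$ and $C>0$ such that, for all sufficiently large $n$,
$$e^{\alpha n - C\sqrt{n \ln n}} \ \leq \ T_R(n) \ \leq \ \sum_{i \leq n} \dim(\pi_i(X) \otimes \Fp) \ \leq \ C n^{\cat(X)-1} e^{\alpha n}.$$ \end{theorem}

In particular, loop space homology decides which finite complexes are $p$-hyperbolic.

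\begin{corollary} \label{Criterion} For a simply connected finite $CW$-complex $X$ and a prime $p$, these conditions are equivalent:
\begin{enumerate}
\item $X$ is $p$-hyperbolic.
\item $X$ is $p$-hyperbolic concentrated in exponents $1, \dots, R$, for some finite $R$.
\item $\alpha_p(X)>0$. \qed
\end{enumerate} \end{corollary}

The closest earlier result is due to Burklund and Senger \cite[Appendix A]{Bur}, who completed work of Henn \cite{Hen} and Iriye \cite{Iri}. They show that $\sum_n \dim(\pi_n(X) \otimes \Fp)t^n$ has the same radius of convergence as the mod $p$ Poincar\'e series of $\Omega X$. A radius of convergence gives a lower bound only along a subsequence, and $\pi_n(X) \otimes \Fp$ does not distinguish torsion from free summands. The main new content of Theorem \ref{Main} is its first inequality, which addresses both points.

As for the torsion itself, McGibbon and Neisendorfer \cite{MN} proved that $T_\infty(n)$ is unbounded unless $X$ is mod $p$ acyclic. Exponential lower bounds have been obtained for many families by means of loop space decompositions, sometimes after discarding finitely many primes \cite{HW,HT,Hua,BCHST}. Boyde obtained them from suitable maps out of a wedge of spheres \cite{Boy1} or a Moore space \cite{Boy2}, and Boyde and Huang \cite{BH} made those bounds explicit. Theorem \ref{Main} needs no decomposition or auxiliary map, and its rate is exact.

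Following \cite{Boy2}, we look for torsion by way of loop space homology. There, a Lie algebra supplies exponentially many classes in loop space homology, and a `sandwich' argument turns them into homotopy summands of controlled order, by factoring a map of large rank through the homotopy groups. That argument needs the classes to be Hurewicz images, which we cannot arrange for a general complex. Our second result plays a similar role, but asks only that the classes come from near the bottom of a connective cover.

\begin{theorem} \label{Sandwich} Let $X$ be a simply connected finite $CW$-complex, let $p$ be a prime, and let $\ell \geq 0$. Write $G_q$ for the $(q-1)$-connected cover of $\Omega X$. There exists $R \in \mathbb{N}$ such that, for all $q \geq R+2$,
$$\rank\big(H_{q+\ell}(G_q;\Fp) \longrightarrow H_{q+\ell}(\Omega X;\Fp)\big) \ \leq \ R \sum_{i=q}^{q+R} t_R(\pi_i(\Omega X)).$$ \end{theorem}

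Both theorems fail for general complexes of finite type, as products of spaces $K(\Z,n)$ show. We also note two limitations. The integer $R$ comes from a compactness argument, and we do not determine which of the exponents $1, \dots, R$ occur. Thus we do not prove the conjecture of Huang and Theriault \cite[Conjecture 1.6]{HT} that a rationally hyperbolic complex has exponentially many $\Z/p^r$-summands for each individual $r$. Secondly, we locate torsion in intervals of length $O(\sqrt{n \ln n})$ (Corollary \ref{windows}), whereas the intervals in \cite{FHT} have bounded length.

Consequences of Theorem \ref{Main} are given in Section \ref{Applications}, and Section \ref{Preamble} sets up notation. Theorem \ref{Sandwich} is proved in Sections \ref{LiftSection} and \ref{SandwichSection}. Sections \ref{CoverSection} and \ref{DepthSection}, which do not depend on those two, produce the homology classes to which it will be applied. The parts are assembled in Section \ref{FinalSection}.

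\section{Applications} \label{Applications}

\subsection{General finite complexes}

In this subsection $X$ is a simply connected finite $CW$-complex. The two bounds of Theorem \ref{Main} are close enough together to give information about short ranges of dimensions.

\begin{corollary} \label{windows} If $\alpha=\alpha_p(X)>0$, then there are constants $R$ and $\kappa$ such that
$$\sum_{n-\kappa\sqrt{n \ln n} \,<\, i \,\leq\, n} t_R(\pi_i(X)) = e^{\alpha n + O(\sqrt{n \ln n})}.$$ \end{corollary}

\begin{proof} Take $\kappa>C/\alpha$. For large $n$, the upper bound of Theorem \ref{Main} in dimension $\lfloor n-\kappa\sqrt{n \ln n} \rfloor$ is less than half of the lower bound in dimension $n$. \end{proof}

Next, at every prime, the torsion of bounded order has at least the growth rate of the free part.

\begin{corollary} If $\pi_*(X) \otimes \Q$ is infinite dimensional, then for each prime $p$ there are constants $R$ and $C'$ such that, for all large $n$,
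$$T_R(n) \geq e^{-C'\sqrt{n \ln n}} \cdot \rank \bigoplus_{i \leq n} \pi_i(X).$$ \end{corollary}

\begin{proof} The rational homotopy of $\Omega X$ grows exponentially and embeds in the rational homology, so $\alpha_p(X)>0$. Since $\rank \pi_i(X) \leq \dim(\pi_i(X) \otimes \Fp)$, the claim follows on comparing the two ends of Theorem \ref{Main}. \end{proof}

\begin{example} Suppose that $f$ is a map of simply connected spaces, with $X$ as its source or target, and that the image of $H_*(\Omega f;\Fp)$ grows exponentially along some sequence of degrees. By Corollary \ref{Criterion}, $X$ is $p$-hyperbolic concentrated in a finite set of exponents. For finite $X$ this removes both the Moore space and the restriction to odd primes from the criterion of \cite{Boy2}, although that criterion is more precise about the exponents. \end{example}

\subsection{Suspensions}

For a suspension, the rate can be read off from the Betti numbers.

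\begin{example} Let $W$ be a connected finite complex whose reduced mod $p$ Betti numbers $w_i$ have sum at least $2$. By the Bott--Samelson theorem, $\Omega \Sigma W$ has Poincar\'e series $(1-\sum w_it^i)^{-1}$. If $\rho<1$ is the positive solution of $\sum w_i \rho^i=1$, then $\Sigma W$ has $T_\infty(n)=\rho^{-n+o(n)}$.

For $W=\mathbb{C}P^2$ this gives $\varphi^{n/2+o(n)}$ at every prime, where $\varphi$ is the golden ratio. The lower bound of \cite{BH}, which applies at odd primes to each large even dimension separately, is $\varphi^{n/5+o(n)}$. For larger complex Grassmannians the base of the exponential in \cite{BH} tends to $1$, while the true base $\rho^{-1}$ is always at least $\varphi^{1/2}$. \end{example}

\section{Common preamble} \label{Preamble}

For the rest of the paper we fix a prime $p$ and a simply connected finite complex $X$ of dimension $d$. Homology and cohomology have coefficients in $\Fp$. We regard $G=\Omega X$ as a topological group, and write $G_q$ for its $(q-1)$-connected cover, so that $G_1=G$. Put
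$$A=H_*(G), \qquad \alpha=\alpha_p(X), \qquad \beta=\dim H_*(X), \qquad \mu_n=\dim(\pi_n(G) \otimes \Fp).$$
The Hilbert series of a graded vector space $V$ is denoted $h_V(t)$, and $\ll$ is the coefficientwise order on power series.

Local systems of chain complexes or spectra on $X$ are the same as objects with an action of $G$. The homology $H_*(X;M)$ of a system $M$ of chain complexes is the homology of the homotopy orbits $M_{hG}$. We will need the system $\mathcal{C}=C_*(G;\Fp)$ given by translation, together with its connective covers $\tau_{\geq n}\mathcal{C}$.

\begin{lemma} \label{truncation} We have $H_*(X;\mathcal{C})=\Fp$. For $n \geq 1$, the homology $H_*(X;\tau_{\geq n}\mathcal{C})$ lies in degrees between $n$ and $n+d$, and has total dimension at most $\beta \dim A_{<n}$. \end{lemma}

\begin{proof} The first claim holds because $G_{hG}$ is contractible. By the Serre spectral sequence, $H_*(X;\tau_{\geq n}\mathcal{C})$ vanishes below degree $n$, and $H_*(X;\tau_{<n}\mathcal{C})$ is additively a subquotient of $H_*(X) \otimes A_{<n}$. The long exact sequence gives $H_j(X;\tau_{\geq n}\mathcal{C}) \cong H_{j+1}(X;\tau_{<n}\mathcal{C})$ for $j \geq 1$, and the lemma follows. \end{proof}

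Estimates of the following kind are familiar from the study of Hilbert series; compare \cite{Ani}.

\begin{lemma} \label{series} Let $h$ be a power series and let $f,g$ be polynomials, all with nonnegative coefficients, such that $h \ll g+fh$. Then $h(t)$ converges at every $t>0$ with $f(t)<1$. In particular, if $h$ has radius of convergence $\rho \in (0,\infty)$, then $f(\rho) \geq 1$. \end{lemma}

\begin{proof} Each partial sum $S$ of $h(t)$ satisfies $S \leq g(t)+f(t)S$. \end{proof}

\begin{corollary} \label{lowerA} The number $\alpha$ is finite. If $\alpha>0$, then $\dim A_{\leq L} \geq e^{\alpha L}/\beta$ for all $L \geq 0$. \end{corollary}

\begin{proof} Let $f$ be the Hilbert series of $H_*(X;\tau_{\geq L+1}\mathcal{C})$. It counts the generators of a minimal semifree resolution of $\tau_{\geq L+1}\mathcal{C}$ over $\mathcal{C}$, so $h_A \ll h_{A_{\leq L}}+fh_A$. By Lemma \ref{truncation}, $f$ is a polynomial with $f(t) \leq \beta t^{L+1} \dim A_{\leq L}$ for $0<t \leq 1$. Lemma \ref{series} now shows that $h_A$ converges near $0$, and that $f(e^{-\alpha}) \geq 1$ when $\alpha>0$. \end{proof}

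\section{Lifting the cohomology of $\Omega X$} \label{LiftSection}

The aim of this section is to find a spectrum $y$ with two opposing properties: every cohomology class of $G$ lifts to $y$-cohomology, but $y$ receives no nonzero maps from the Brown--Peterson spectrum $BP$. We write $\St$ for the Steenrod algebra, and $\xi_i$, $\tau_i$ for Milnor's generators of its dual $\St_*$.

We use the Thom spectra $y(k)$ over $\Omega J_{p^k-1}S^2 \to \Omega^2S^3$; see \cite{Mah} and \cite[Section 3]{MRS}. These are connective $p$-local $A_\infty$-ring spectra with $A_\infty$-maps $y(k) \to H\Fp$. On homology this map is injective, and its image is the subalgebra generated by $\xi_1, \dots, \xi_k$ and, for odd $p$, by $\tau_0, \dots, \tau_{k-1}$. Fix $y=y(k)$, with $k$ so large that $y \to H\Fp$ is an isomorphism on $\pi_i$ for $i \leq d$. Since $\pi_0(y)=\Fp$, the identity of $y$ has order $p$, and each $\pi_i(y)$ is finite.

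\begin{proposition} \label{lifting} The left $y$-module $y \wedge G_+$ is free. Consequently $y^*(G) \to H^*(G)$ is surjective. \end{proposition}

\begin{proof} For a left $y$-module $M$ write $\overline{M}=H\Fp \wedge_y M$. If $M$ is bounded below then, since $\pi_0(y)=\Fp$, it has a cell structure whose cells correspond to a basis of $\pi_*(\overline{M})$. In particular $M$ and $\overline{M}$ have the same connectivity and the same lowest homotopy group.

We construct a tower $\dots \to M_1 \to M_0=y \wedge G_+$ of local systems of $y$-modules on $X$, such that $M_n$ is $n$-connective and $\overline{M}_n \to \overline{M}_0=\mathcal{C}$ is the cover $\tau_{\geq n}\mathcal{C}$. Suppose that $M_n$ is given. Then $\pi_n(M_n)=A_n$, and truncation gives a map
$$M_n \longrightarrow \Sigma^n H\Fp \otimes A_n,$$
where $\otimes A_n$ denotes a sum indexed by a basis of $A_n$. The target is a constant system, because $X$ is simply connected. This map therefore corresponds to a map of $y$-modules out of $(M_n)_{hG}$. By Lemma \ref{truncation}, the latter module has cells only in dimensions at most $n+d$. By our choice of $y$, the map lifts to a map of local systems
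$$f_n : M_n \longrightarrow \Sigma^n y \otimes A_n$$
with constant target, which is an isomorphism on $\pi_n$. Let $M_{n+1}$ be its fibre. The map $\overline{f}_n:\tau_{\geq n}\mathcal{C} \to \Sigma^nH\Fp \otimes A_n$ is also an isomorphism on $\pi_n$, so $\overline{M}_{n+1}=\tau_{\geq n+1}\mathcal{C}$. Hence $M_{n+1}$ is $(n+1)$-connective, and the induction continues.

The composite $\pi_n(M_n) \to y_n(G) \to H_n(G)$ is an isomorphism for every $n$, so a basis of $H_*(G)$ lifts to $y_*(G)$. The resulting map from a free $y$-module to $y \wedge G_+$ becomes an equivalence on applying $H\Fp \wedge_y -$, and is therefore an equivalence. Finally, a class in $H^n(G)$ is a $y$-module map $y \wedge G_+ \to \Sigma^n H\Fp$, and by freeness this lifts to $\Sigma^n y$. \end{proof}

The next lemma is a variant of the vanishing results in \cite[Section 3]{Rav}.

\begin{lemma} \label{noMaps} We have $[\Sigma^j BP,y]=0$ for every integer $j$. \end{lemma}

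\begin{proof} Both spectra are bounded below and of finite type over $\Z_{(p)}$, and $y$ is $p$-complete. By the Adams spectral sequence it is enough to show that $\Ext_{\St}(H^*y,H^*BP)=0$.

Put $b_i=\xi_i$ for odd $p$, and $b_i=\xi_i^2$ for $p=2$, so that $H_*BP=\Fp[b_1,b_2,\dots] \subset \St_*$. For $u \geq 2$, let $\Gamma \subset \St_*$ be generated by all of the $b_i^p$, together with the $\xi_i$ and (for odd $p$) the $\tau_i$ with $i<u$. Milnor's coproduct formulas show that $\Gamma$ is a sub-Hopf algebra, and that the remaining generators are primitive in $\St_* \hq \Gamma$. The dual of this quotient is thus a normal sub-Hopf algebra $\mathcal{B} \subset \St$. As an algebra, $\mathcal{B}$ is the tensor product of an exterior algebra with
$$\mathcal{D}=\bigotimes_{i \geq u} \Fp[D_i]/(D_i^p),$$
where $D_i$ is dual to $b_i$. The algebra $H_*y$ is finitely generated, so we may choose $u$ so large that its coaction takes values in $\Gamma \otimes H_*y$. Then $\mathcal{B}$ acts trivially on $H^*y$.

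The coaction of $\St_* \hq \Gamma$ on $H_*BP$ sends $b_i$ to $b_i \otimes 1+1 \otimes b_i$, so $D_i$ acts as $\partial/\partial b_i$. Hence $H_*BP$ is free over the subalgebra generated by any finite set of the $D_i$. Passing to the colimit gives $\Tor^{\mathcal{D}}_s(H_*BP,\Fp)=0$ for $s>0$. This also holds for $s=0$, because any polynomial $f$ equals $\partial(b_if)/\partial b_i$ for large $i$. By change of rings $\Tor^{\mathcal{B}}(H_*BP,\Fp)=0$, and dually $\Ext_{\mathcal{B}}(\Fp,H^*BP)=0$. The spectral sequence
$$\Ext_{\St \hq \mathcal{B}}\big(H^*y,\Ext_{\mathcal{B}}(\Fp,H^*BP)\big) \Longrightarrow \Ext_{\St}(H^*y,H^*BP)$$
completes the proof. \end{proof}

\section{Proof of Theorem \ref{Sandwich}} \label{SandwichSection}

We now show that a connective spectrum can have many cohomology classes which lift to $y$ only if it has many homotopy summands of small order. We first treat spectra having no such summands, and then deduce an inequality by compactness. Fix $\ell \geq 0$.

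Let $I$ be the Brown--Comenetz dual of $y$ \cite{BC}. Its identity has order $p$, and dualizing $y \to H\Fp$ gives a map $H\Fp \to I$. Since $y$ has finite homotopy groups, $y^n(E) \cong \Hom(I_n(E),\Q/\Z)$ for every spectrum $E$, and $y^n(E) \to H^n(E)$ is dual to $H_n(E) \to I_n(E)$. Lemma \ref{noMaps} says that $BP \wedge I \simeq *$.

Let $F_0$ be a finite connective $\ell$-skeleton of $H\Fp$. We factor the composite $F_0 \to H\Fp \to I$ through finite spectra,
$$F_0 \longrightarrow F_1 \longrightarrow \dots \longrightarrow F_{\ell+1} \longrightarrow F' \longrightarrow I,$$
as follows. Given $F_k \to I$, write $I$ as a filtered colimit of finite spectra under $F_k$. Since $BP \wedge I \simeq *$, one of these, $F_{k+1}$, has the property that $F_k \to BP \wedge F_{k+1}$ is null. Then $BP \wedge F_k \to BP \wedge F_{k+1}$ is null as well. Lastly, put $F'=F_{\ell+1}/p$; the map to $I$ extends over $F'$ because $p$ annihilates $I$. For any spectrum $E$, define
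$$\Phi(E)=\mathrm{Im}\big(\pi_\ell(F_0 \wedge E) \longrightarrow \pi_\ell(F' \wedge E)\big).$$

\begin{lemma} \label{qualitative} Let $E$ be a connective $p$-local spectrum, not necessarily of finite type. If the torsion subgroup of each $\pi_j(E)$ is divisible, then $\Phi(E)=0$. \end{lemma}

\begin{proof} The $j$-th homotopy group of the $p$-completion of $E$ is an extension of $\Hom(\Z/p^\infty,\pi_{j-1}E)$ by $\Ext(\Z/p^\infty,\pi_jE)$. The first group is always torsion free. Under our hypothesis the second is the $p$-adic completion of a torsion free group, so is torsion free too. Completion does not change $F' \wedge E$. We may therefore assume that $\pi_*(E)$ is torsion free.

We prove by induction on $k \leq \ell+1$ that $\pi_\ell(F_0 \wedge E) \to \pi_\ell(F_k \wedge E)$ is zero for every $(\ell+1-k)$-connective $p$-local $E$ with torsion free homotopy. For $k=0$ the domain vanishes.

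Let $k>0$. The $p$-local cells of $BP$ are even dimensional, so their attaching maps have finite order. Hence every map $S^j \to E$ extends over $\Sigma^jBP$. Choose a map $W \to E$ which is surjective on homotopy, where $W$ is a wedge of spectra $\Sigma^jBP$ with $j \geq \ell+1-k$. Its cofibre $E'$ has $\pi_j(E') \subset \pi_{j-1}(W)$, so $E'$ is $(\ell+2-k)$-connective and has torsion free homotopy. By the inductive hypothesis for $E'$, the image of $\pi_\ell(F_0 \wedge E)$ in $\pi_\ell(F_{k-1} \wedge E)$ comes from $\pi_\ell(F_{k-1} \wedge W)$. This last group maps trivially to $\pi_\ell(F_k \wedge W)$, which completes the induction. The case $k=\ell+1$ gives the lemma. \end{proof}

The following argument is an instance of the correspondence between Serre subcategories of coherent functors and definable classes of spectra \cite{Kra}. We give it directly.

\begin{proposition} \label{quantitative} There exists $R \in \mathbb{N}$ such that every connective spectrum $E$ whose homotopy groups are finitely generated $\Z_{(p)}$-modules satisfies
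$$\rank\big(y^\ell(E) \longrightarrow H^\ell(E)\big) \leq R \sum_{j=0}^R t_R(\pi_j(E)).$$ \end{proposition}

\begin{proof} The left side equals the rank of $H_\ell(E) \to I_\ell(E)$. The map $\pi_\ell(F_0 \wedge E) \to H_\ell(E)$ is onto, so this rank is at most the length of the finite group $\Phi(E)$. If the proposition is false, then for each $R$ there is a spectrum $E_R$ as in the statement with
\begin{equation} \label{counter} c_R:=\mathrm{length}\ \Phi(E_R) > R \sum_{j=0}^R t_R(\pi_j(E_R)). \end{equation}

Let $\mathcal{V}$ be the abelian category of sequences $(V_R)_{R \in \mathbb{N}}$ of finitely generated $\Z_{(p)}$-modules. The sequences with $\mathrm{length}(V_R)/c_R \to 0$ form a Serre subcategory $\mathcal{N}$. The essentially small abelian category $\mathcal{V}/\mathcal{N}$ has a faithful exact functor to abelian groups \cite{Fre}. We obtain an exact functor $\Theta$ on $\mathcal{V}$ which annihilates precisely the objects of $\mathcal{N}$. Now
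$$F \longmapsto \Theta\big((\pi_j(F \wedge E_R))_R\big), \qquad j \in \Z,$$
is a homology theory on finite spectra. By Adams' representability theorem \cite{Ada}, it is represented by a spectrum $E_\infty$, which is connective and $p$-local.

For an abelian group $M$, let $M[p]$ be the kernel of $p$, and let $U_k(M)=M[p]/(M[p] \cap p^kM)$. This construction commutes with exact functors, and has length $t_k(M)$ on a finitely generated $\Z_{(p)}$-module. For fixed $j$ and $k$, \eqref{counter} shows that $(U_k(\pi_jE_R))_R$ belongs to $\mathcal{N}$. Thus $U_k(\pi_jE_\infty)=0$. In other words, each element of order $p$ in $\pi_j(E_\infty)$ is divisible by every power of $p$.

It follows that the torsion subgroup of $\pi_j(E_\infty)$ is divisible. Indeed, if $x$ has order $p^a$, write $p^{a-1}x=p^az$; then $x-pz$ has smaller order, and we may induct on $a$. Lemma \ref{qualitative} now gives
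$$0=\Phi(E_\infty)=\Theta\big((\Phi(E_R))_R\big).$$
So $(\Phi(E_R))_R$ lies in $\mathcal{N}$, which contradicts the definition of $c_R$. \end{proof}

\begin{proof}[Proof of Theorem \ref{Sandwich}] Take $R$ from Proposition \ref{quantitative}, and let $q \geq R+2$. The rank to be estimated is that of $H^{q+\ell}(G) \to H^{q+\ell}(G_q)$. By Proposition \ref{lifting}, every class in the image of this map lifts to $y^{q+\ell}(G_q)$. Apply Proposition \ref{quantitative} to the $p$-localization $E$ of $\Sigma^{-q}\Sigma^\infty G_q$. By the Freudenthal theorem, $\pi_j(E)=\pi_{q+j}(G)_{(p)}$ for $0 \leq j \leq R$, and the result follows. \end{proof}

\section{Homology of connective covers} \label{CoverSection}

To use Theorem \ref{Sandwich} we must know how much of $A$ comes from $G_q$. In this section we bound the loss in terms of the lower homotopy groups, and in turn bound the homotopy groups in terms of $A$. From now on, Hopf algebras are connected, graded, and of finite type over $\Fp$. We use the structure theory of \cite{MM}, and write $P$ for primitives and $Q$ for indecomposables.

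\subsection{Counting generators}

Let $B$ be a commutative Hopf algebra. By Borel's theorem, $B$ is a tensor product of algebras of the form $\Fp[x]$, $\Fp[x]/(x^{p^i})$, or (when $p$ and the degree of $x$ are odd) $\Lambda(x)$. Let $\lambda_n(B)$ be the number of nonzero elements of degree $n$ among the powers $x^{p^j}$, $j \geq 0$, of these generators. For cocommutative $B$, define $\lambda_n(B)$ using the dual. In either case
\begin{equation} \label{borel} h_B(t)=\prod_{n \geq 1} \phi_n(t)^{\lambda_n(B)}, \qquad \phi_n(t)=\begin{cases} 1+t^n & p \text{ and } n \text{ odd,} \\ 1+t^n+\dots+t^{(p-1)n} & \text{otherwise.} \end{cases} \end{equation}

\begin{lemma} \label{lambda} The numbers $\lambda_n(B)$ depend only on $h_B$, and $\lambda_n(B) \leq \dim B_n$. Moreover:
\begin{enumerate}
\item If $B' \subset B$ is a normal sub-Hopf algebra, then $\lambda_n(B)=\lambda_n(B')+\lambda_n(B \hq B')$. In particular, $\lambda_n$ does not increase on passing to a subquotient of a bicommutative Hopf algebra.
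\item If $B$ is cocommutative, then $\dim (PB)_n \leq \lambda_n(B) \leq \dim (PB)_{\leq n}$.
\end{enumerate} \end{lemma}

\begin{proof} The first two claims are read off from \eqref{borel}. Part (1) holds because $h_B=h_{B'}h_{B \hq B'}$. Part (2) holds because $\dim(PB)_n$ is the number of generators of the dual in degree $n$. \end{proof}

We abbreviate $\lambda_n(A)$ to $\lambda_n$. Two universal sequences will appear as error terms:
$$\sigma_i=\dim \St^i+\dim \St^{i-1}, \qquad \omega_i=\mathrm{length}\ \pi_i(S/p),$$
where $S/p$ is the Moore spectrum. Both are bounded by $e^{o(i)}$. For $\sigma_i$ this is because $\St_*$ has $O(\ln i)$ generators in degrees at most $i$. For $\omega_i$, the Adams vanishing line for $S/p$ confines the $i$-stem to filtration $O(i)$, and the May $E_1$-term has $O(\ln^2 i)$ generators in stems at most $i$. Hence $\omega_i \leq e^{O(\ln^3 i)}$; compare \cite{Bur}.

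By the calculations of Serre and Cartan \cite{Car}, $H=H^*(K(\pi_q(G),q))$ is primitively generated, and $PH$ is generated over $\St$ by at most $\mu_q$ classes in each of the degrees $q$ and $q+1$. Therefore
\begin{equation} \label{EM} \lambda_n(H)=\dim (PH)^n \leq \mu_q\sigma_{n-q}. \end{equation}

\subsection{Killing one homotopy group}

The next lemma belongs to the theory of multiplicative fibrations of Moore and Smith \cite{Smi,MS}. We include a proof of the form we need.

\begin{lemma} \label{oneStep} Let $q \geq 1$, and consider the fibration $G_{q+1} \to G_q \xrightarrow{f} K(\pi_q(G),q)$. The image of $H^*(G_q)$ in $H^*(G_{q+1})$ is $H^*(G_q) \hq \mathrm{Im}(f^*)$. The algebra $H^*(G_{q+1})$ is generated by this image together with at most $\mu_q\sigma_{n+1-q}$ further elements in each degree $n$. \end{lemma}

\begin{proof} Let $H$ be as above. As $f$ is a loop map, $f^*$ has a Hopf kernel $N \subset H$. It is generated by the primitives of $H$ which $f^*$ annihilates, all of which have degree greater than $q$. The $p$-th power is injective on those of even degree, and on all of them if $p=2$. Thus $N=\Lambda(u_i) \otimes \Fp[v_j]$ for some primitives $u_i$ and $v_j$, and there are no $u_i$ if $p=2$ or $q=1$.

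The Eilenberg--Moore spectral sequence converges to $H^*(G_{q+1})$. For $q=1$ this uses \cite{Dwy} and the fact that $\pi_1(G)$ acts trivially on $H^*(G_2)$. Since $H$ is free over $N$, and $H^*(G_q)$ is free over $H \hq N=\mathrm{Im}(f^*)$, change of rings gives an isomorphism of algebras
$$E_2=\big(H^*(G_q) \hq \mathrm{Im}(f^*)\big) \otimes \Tor^N(\Fp,\Fp).$$
The second factor is the tensor product of a divided power algebra on classes $\bar{u}_i$ and an exterior algebra on classes $\bar{v}_j$. These lie in column $-1$, and have total degrees $|u_i|-1$ and $|v_j|-1$. If there are no $u_i$, then $E_2$ is generated by columns $0$ and $-1$, so the spectral sequence collapses.

Otherwise $p$ is odd and $q \geq 2$. For a primitive $u$ of degree $2k+1$, let $u'$ be the Bockstein of $\mathcal{P}^ku$. This operation takes distinct odd dimensional members of Cartan's generating set for $H$ to distinct generators, so it is injective on primitives. It preserves $PN$, and $|u'|=2kp+2$ is not divisible by $p$. We may therefore choose the $v_j$ to include all of the $u_i'$. The first differential on the divided powers $\bar{u}_i^{[a]}$ is, up to a unit,
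$$d_{p-1}\big(\bar{u}_i^{[a]}\big)=\overline{u_i'} \cdot \bar{u}_i^{[a-p]} \qquad (a \geq p).$$
This is the classical formula in the path fibration of $K(\Z/p,2k+1)$ \cite{Smi}, and it holds here by naturality, because $f^*(u_i)=0$. So $E_p$ is the tensor product of column $0$, the algebras $\Fp[\bar{u}_i]/(\bar{u}_i^p)$, and the exterior algebra on the remaining $\bar{v}_j$. It is generated by columns $0$ and $-1$, and hence equals $E_\infty$.

In both cases column $0$ survives intact, which is the first claim. There are at most $\dim(PH)^{n+1}$ other generators in degree $n$, so \eqref{EM} gives the second. \end{proof}

\subsection{Comparing homotopy and homology}

Let $A(q) \subset A$ be the image of $H_*(G_q)$.

\begin{proposition} \label{compare} For all $n,q \geq 1$,
\begin{equation} \label{image} \dim A(q)_n \geq \lambda_n-\sum_{j<q}\mu_j\sigma_{n-j}. \end{equation}
There is also a sequence $\varepsilon_n=e^{o(n)}$ such that, for $n \geq 4$,
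\begin{equation} \label{homotopy} \mu_n \leq \sum_{i \leq n}\lambda_i\omega_{n-i}+\varepsilon_n\sum_{j \leq n/2+1}\mu_j. \end{equation} \end{proposition}

\begin{proof} By the dual of the first part of Lemma \ref{oneStep}, the image of $H_*(G_{j+1})$ in $H_*(G_j)$ is the Hopf kernel of the map to $H_*(K(\pi_j(G),j))$. Pushing forward to $A$, we see that $A(j+1)$ is normal in $A(j)$, and that $A(j) \hq A(j+1)$ is a subquotient of $H_*(K(\pi_j(G),j))$. By Lemma \ref{lambda} and \eqref{EM},
$$\lambda_n(A(j))-\lambda_n(A(j+1)) \leq \mu_j\sigma_{n-j}.$$
Summing over $j<q$ proves \eqref{image}.

For \eqref{homotopy}, take $q=\lfloor n/2 \rfloor+2$, so that $q \leq n \leq 2q-2$. There are no decomposables in $H^*(G_q)$ below degree $2q$, and $\dim Q^iH^*(G) \leq \lambda_i$. Repeated use of the second part of Lemma \ref{oneStep} therefore gives
$$\dim H^i(G_q) \leq \lambda_i+\sum_{j<q}\mu_j\sigma_{i+1-j} \qquad (q \leq i \leq n).$$
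By the Freudenthal theorem, $\pi_n(G) \otimes \Fp$ embeds in $\pi_n(S/p \wedge \Sigma^\infty G_q)$. After localization, $\Sigma^\infty G_q$ has a cell structure with $\dim \widetilde{H}^i(G_q)$ cells in dimension $i$. Hence $\mu_n \leq \sum_{i=q}^n \omega_{n-i}\dim H^i(G_q)$, and \eqref{homotopy} holds with $\varepsilon_n=(\sum_{i \leq n}\omega_i)(\sum_{i \leq n}\sigma_i)$. \end{proof}

\begin{corollary} \label{upperPi} Let $\gamma>0$ and $c \geq 0$. If $\lambda_n=O(n^ce^{\gamma n})$, then $\mu_n=O(n^ce^{\gamma n})$. \end{corollary}

\begin{proof} Since $\sum \omega_ie^{-\gamma i}$ converges, the first sum in \eqref{homotopy} is at most $K n^ce^{\gamma n}$ for some $K$. Choose $n_0 \geq 4$ such that $n\varepsilon_ne^{\gamma(n/2+1)} \leq \frac{1}{2}e^{\gamma n}$ for $n \geq n_0$. Then choose $K' \geq 2K$ such that $\mu_n \leq K'n^ce^{\gamma n}$ for $n<n_0$. By \eqref{homotopy} and induction, this bound holds for all $n$. \end{proof}

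\section{Hopf algebras of finite depth} \label{DepthSection}

Throughout this section we assume that $\alpha>0$. Our goal is Proposition \ref{manyGenerators}, which says that the numbers $\lambda_n$ never fall far behind $e^{\alpha n}$ for long. We will count commutators in a finitely generated subalgebra of $A$, and for this we first need a uniform upper bound on the size of such subalgebras.

The topological input is the depth theorem of F\'elix, Halperin, Lemaire and Thomas.

\begin{theorem}{\cite{FHLT}} \label{depth} There is an integer $m \leq \cat(X)$ such that $\Ext^m_A(\Fp,A) \neq 0$. \qed \end{theorem}

\subsection{A uniform upper bound}

Let $B$ be a cocommutative Hopf algebra. Modules are graded, their maps have degree zero, and $B$ acts diagonally on tensor products. For any module $Y$ the module $B \otimes Y$ is free. Indeed, the map $b \otimes z \mapsto b \cdot (1 \otimes z)$ differs from the identity by terms of lower degree in the first factor, so is bijective.

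\begin{lemma} \label{freeSub} Let $F$ be a free $B$-module generated in a single degree $q$. Let $U$ be a subspace of $F_{q+c}$, where $c \leq D$, and put $Z=B/B_{>D}$. Then the map $B \otimes U \to F \otimes Z$ given by $b \otimes u \mapsto b \cdot (u \otimes 1)$ is injective. \end{lemma}

\begin{proof} The module $F \otimes Z$ is free and bounded below, so it is enough to show that $F_{q+c} \otimes 1$ injects into $\Fp \otimes_B(F \otimes Z)$. This can be checked one summand of $F$ at a time, so we may take $F=B$. Let $\chi$ be the antipode. The map $B \otimes Z \to Z$ given by $b \otimes z \mapsto \chi(b)z$ factors through $\Fp \otimes_B(B \otimes Z)$, and it is injective on $B_c \otimes 1$. \end{proof}

Fix $m$ as in Theorem \ref{depth}. If $m$ were $0$, then $A$ would have a trivial one-dimensional submodule $U$, and Lemma \ref{freeSub} would embed $A$ in the finite dimensional space $U \otimes Z$. Since $\alpha>0$, we must have $m \geq 1$.

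We next express the nonvanishing of $\Ext$ by a finite amount of data, so that it passes to subalgebras. This device is used for Lie algebras in \cite{FHT2}. Let $P^B$ be the bar resolution of $\Fp$, with $P^B_j=B \otimes B_{>0}^{\otimes j}$. For a fixed integer $s$, let $F^B$ be the free $B$-module on one generator of degree $s$. For some $s$, there is a cocycle in $\Hom_A(P^A_m,F^A)$ which is not a coboundary. The complex $\Hom_A(P^A,F^A)$ is the linear dual of a chain complex with terms $\bigoplus_e (F^A_e)^* \otimes (A_{>0}^{\otimes j})_e$, so our cocycle pairs to $1$ with some cycle. That is, there is a functional
\begin{equation} \label{functional} \psi(f)=\sum_{i=1}^k \theta_i(f(w_i)), \qquad w_i \in (A_{>0}^{\otimes m})_{e_i}, \quad \theta_i \in (F^A_{e_i})^*, \end{equation}
which vanishes on coboundaries and takes the value $1$ on a cocycle. Choose $D \geq 1$ with $e_i \leq D$ and $e_i-s \leq D$ for all $i$.

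Now let $B \subset A$ be any sub-Hopf algebra containing $A_{\leq D}$. Formula \eqref{functional} also defines a functional on $\Hom_B(P^B_m,F^B)$. Since $A$ is free over $B$, there is a $B$-linear retraction $A \to B$. Restricting cochains and composing with this retraction gives a surjection of complexes $\Hom_A(P^A,F^A) \to \Hom_B(P^B,F^B)$ which commutes with $\psi$. So for $B$ too, $\psi$ vanishes on coboundaries, and there is a cocycle $\zeta$ with $\psi(\zeta)=1$.

\begin{lemma} \label{inequality} There is a constant $C_0$ such that, for every such $B$ and all $l,n \geq 0$, the dimensions $b_i=\dim B_i$ satisfy
$$b_l\, b_n^m \leq C_0 \sum b_{n+j_1} \cdots b_{n+j_m}.$$
The sum is over all $j_1, \dots, j_m \geq 1$ with $|j_1+\dots+j_m-l| \leq D$. \end{lemma}

\begin{proof} Write $P=P^B$ and $F=F^B$, and put
$$N=(B/B_{>n})^{\otimes m}, \qquad V=B_n^{\otimes m} \subset N, \qquad M=(B_{>n})^{\otimes m}.$$
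The submodule $V$ has trivial action and lies in degree $mn$. The $m$-th tensor power of the complex $B_{>n} \to B$ is a resolution
$$0 \longrightarrow M \longrightarrow W_{m-1} \longrightarrow \dots \longrightarrow W_0 \longrightarrow N \longrightarrow 0.$$
Each $W_j$ is a sum of tensor products having $B$ as a factor, so is free. Choose a chain map from the free resolution $P \otimes N$ of $N$ to this one, and let $g:P_m \otimes N \to M$ be its component in degree $m$.

Since $F \otimes (N/V)$ is free, there is a retraction of modules $F \otimes N \to F \otimes V$. Its composite with $\zeta \otimes 1_N$ is a cocycle representing a class in $\Ext^m_B(N,F \otimes V)$. By dimension shifting, this class is also represented by $\eta \circ g$ for some module map $\eta:M \to F \otimes V$. The restriction $f$ of $\eta \circ g$ to $P_m \otimes V$ is then cohomologous to $\zeta \otimes 1_V$ in
$$\Hom_B(P \otimes V,F \otimes V)=\Hom_B(P,F) \otimes \End(V).$$
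Applying $\psi \otimes 1$ gives $v=\sum_{i=1}^k(\theta_i \otimes 1)f(w_i \otimes v)$ for every $v \in V$. Hence $\dim f(w_i \otimes V) \geq b_n^m/k$ for some $i$.

Choose a subspace $U \subset M_{mn+e_i}$ which $\eta$ maps isomorphically onto $f(w_i \otimes V)$. The free module $F \otimes V$ is generated in degree $mn+s$, and $e_i-s \leq D$. By Lemma \ref{freeSub}, the composite
$$B \otimes U \longrightarrow M \otimes Z \xrightarrow{\eta \otimes 1} F \otimes V \otimes Z$$
is injective, and so its first map is injective. Comparing dimensions in degree $mn+e_i+l$ gives
$$\frac{b_l\,b_n^m}{k} \leq \sum_{c=0}^D b_c \dim M_{mn+l+e_i-c}.$$
The lemma follows, with $C_0=k \dim A_{\leq D}$. \end{proof}

Write $\alpha(B)=\limsup_n \frac{1}{n}\ln \dim B_{\leq n}$, so that $0 \leq \alpha(B) \leq \alpha$.

\begin{proposition} \label{uniform} There is a constant $K$ such that every sub-Hopf algebra $B \subset A$ containing $A_{\leq D}$ satisfies $\dim B_l \leq K(l+1)^{m-1}e^{\alpha(B)l}$ for all $l \geq 0$. \end{proposition}

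\begin{proof} Put $C_1=(2D+1)C_0$. As $\alpha(B) \leq \alpha$, it is enough to show that $b_l \leq C_1(l+D)^{m-1}e^{\alpha(B)(l+D)}$. If this fails for some $l$, then there is a positive $t<e^{-\alpha(B)}$ with $b_lt^{l+D} \geq C_1(l+D)^{m-1}$. Set $x_n=b_nt^n$. The sum in Lemma \ref{inequality} has at most $(2D+1)(l+D)^{m-1}$ terms. Multiplying that inequality by $t^{mn+l+D}$, and using $t<1$, we obtain
$$b_lt^{l+D}x_n^m \leq C_1(l+D)^{m-1}\max_{1 \leq j \leq l+D}x_{n+j}^m.$$
So for every $n$ there is $n'>n$ with $x_{n'} \geq x_n$. Since $x_0=1$, we have $b_n \geq t^{-n}$ for infinitely many $n$, which contradicts $t<e^{-\alpha(B)}$. \end{proof}

\subsection{Counting commutators}

\begin{proposition} \label{manyGenerators} We have $\max_{i \leq n}\lambda_i \geq e^{\alpha n-O(\sqrt{n \ln n})}$. \end{proposition}

\begin{proof} Let $n$ be large, and put $L=\lceil \sqrt{n \ln n}\, \rceil$, so that $D \leq L \leq n$. No constant below depends on $n$. Let $B$ be the subalgebra generated by $A_{\leq L}$, which is a sub-Hopf algebra. Corollary \ref{lowerA} and Proposition \ref{uniform} give
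$$e^{\alpha L}/\beta \leq \dim B_{\leq L} \leq K(L+1)^me^{\alpha(B)L},$$
and hence
\begin{equation} \label{rates} \alpha(B) \geq \alpha-O(\ln L/L). \end{equation}
In particular we may assume that $\alpha(B) \geq \alpha/2$. Let $\rho=e^{-\alpha(B)}$, the radius of convergence of $h_B$.

For each $a \geq 0$, the left ideal $B_{>a}$ is generated in degrees $a+1, \dots, a+L$. By Lemma \ref{series}, $\sum_{a<j \leq a+L}b_j\rho^j \geq 1$. For $0<x<1$, it follows that $h_B(\rho x) \geq \sum_{i \geq 0}x^{iL}$. Combining this with Proposition \ref{uniform}, we obtain a constant $K_1$ such that
\begin{equation} \label{pole} \frac{1}{n(1-x)} \leq h_B(\rho x) \leq \frac{K_1}{(1-x)^m}. \end{equation}

Filter $B$ by the powers of its augmentation ideal. The associated graded Hopf algebra $\gr B$ has the same Hilbert series as $B$. It is generated by $QB$, which is primitive and lies in degrees at most $L$. Let $\mathfrak{g} \subset P(\gr B)$ be the span of $QB$ and all graded commutators $[z_1,[z_2,\dots,[z_{a-1},z_a] \dots ]]$ of its elements. This is the submodule generated by $QB$ under the adjoint action of $\gr B$, so it is closed under commutators. Put $g_j=\dim \mathfrak{g}_j$.

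Ordered monomials in a basis of $\mathfrak{g}$ span $\gr B$. In the other direction, Lemma \ref{lambda} gives $g_j \leq \lambda_j(\gr B)=\lambda_j(B)$. Using \eqref{borel}, we conclude that
$$\prod_j(1+t^j)^{g_j} \ll h_B(t) \ll \prod_j(1-t^j)^{-g_j}.$$
Taking logarithms, and writing $c=1-e^{-\alpha/2}$, we get
\begin{equation} \label{logs} c \ln h_B(t) \leq h_{\mathfrak{g}}(t) \leq 2 \ln h_B(t) \qquad (0<t<\rho). \end{equation}

We evaluate \eqref{pole} and \eqref{logs} at two points. First take $x=1-\frac{1}{2n}$, so that $x^n \geq \frac{1}{2}$. This gives a constant $K_2$ with
$$\sum_{j \leq n}g_j\rho^j \leq 2h_{\mathfrak{g}}(\rho x) \leq K_2 \ln n.$$
Next take $t=\rho(1-n^{-\kappa})$, where $\kappa$ is defined by $c(\kappa-1)=K_2+1$. Then $h_{\mathfrak{g}}(t) \geq (K_2+1)\ln n$, and so $\sum_{j>n}g_jt^j \geq 1$.

Each of the commutators above which has degree greater than $n$ has a final segment with degree in $(n-L,n]$. Thus $\mathfrak{g}_{>n}$ lies in the $\gr B$-submodule generated by the $\mathfrak{g}_j$ with $n-L<j \leq n$. At our second point $t$, this implies
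$$1 \leq \sum_{j>n}g_jt^j \leq h_B(t)\sum_{n-L<j \leq n}g_jt^j \leq K_1n^{\kappa m+1}\rho^{n-L}\max_{j \leq n}g_j.$$
By \eqref{rates} and the choice of $L$, we deduce that $\max_{j \leq n}g_j \geq e^{\alpha n-O(\sqrt{n \ln n})}$. Finally, for $j \leq n$, Lemma \ref{lambda}(2) gives
$$g_j \leq \lambda_j(B) \leq \dim(PB)_{\leq n} \leq \dim(PA)_{\leq n} \leq n \max_{i \leq n}\lambda_i,$$
and the proposition follows. \end{proof}

\section{Proof of Theorem \ref{Main}} \label{FinalSection}

It remains to find degrees $n$ in which $\lambda_n$ is large, and is mostly accounted for by a cover $G_{n-\ell}$ with $\ell$ independent of $n$. Theorem \ref{Sandwich} will then supply the torsion.

\begin{proof}[Proof of Theorem \ref{Main}] We always have $T_R(n) \leq T_\infty(n) \leq \sum_{i \leq n}\dim(\pi_i(X) \otimes \Fp)=\sum_{j<n}\mu_j$. If $\alpha=0$, then Corollary \ref{upperPi} applies with every $\gamma>0$, so the limit in the theorem is $0$.

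Suppose that $\alpha>0$. Proposition \ref{uniform}, with $B=A$, and Corollary \ref{upperPi} give
\begin{equation} \label{upper} \lambda_n=O(n^{m-1}e^{\alpha n}), \qquad \mu_n=O(n^{m-1}e^{\alpha n}). \end{equation}
As $m \leq \cat(X)$, summing the second estimate proves the upper bound. Only the lower bound is left to prove, since the two bounds together determine the limit.

Let $K_3=\sum_{i \geq 0}\omega_ie^{-\alpha i/2}$, and choose $\ell$ so large that
$$K_3\sum_{i>\ell}\sigma_ie^{-\alpha i/2} \leq \tfrac{1}{4}.$$
This is possible because $\omega_i$ and $\sigma_i$ are subexponential. Let $R$ be given by Theorem \ref{Sandwich} for this value of $\ell$.

Given a large integer $N$, choose $n \in \{1, \dots, N\}$ to maximize $\lambda_ne^{-\alpha n/2}$. By Proposition \ref{manyGenerators}, the maximum is at least $e^{\alpha N/2-O(\sqrt{N \ln N})}$. By \eqref{upper}, it is $O(N^{m-1}e^{\alpha n/2})$. Therefore
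\begin{equation} \label{goodDegree} n \geq N-O(\sqrt{N \ln N}) \qquad \text{and} \qquad \lambda_n \geq e^{\alpha N-O(\sqrt{N \ln N})}. \end{equation}

The choice of $n$ also ensures that $\lambda_i \leq e^{-\alpha(n-i)/2}\lambda_n$ for all $i \leq n$. Substitute this into the first term of \eqref{homotopy}, and use \eqref{upper} for the second. We find, uniformly in $j \leq n$, that
$$\mu_j \leq K_3e^{-\alpha(n-j)/2}\lambda_n+O(e^{2\alpha n/3}).$$
By the choice of $\ell$ and \eqref{goodDegree}, once $N$ is large we have
$$\sum_{j<n-\ell}\mu_j\sigma_{n-j} \leq \tfrac{1}{4}\lambda_n+O(e^{3\alpha n/4}) \leq \tfrac{1}{2}\lambda_n.$$
Now \eqref{image} shows that $H_n(G_{n-\ell}) \to H_n(G)$ has rank at least $\lambda_n/2$. Applying Theorem \ref{Sandwich} with $q=n-\ell$, and recalling that $\pi_i(G)=\pi_{i+1}(X)$, we obtain
$$T_R(N+R+1) \geq \frac{\lambda_n}{2R} \geq e^{\alpha N-O(\sqrt{N \ln N})}.$$
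Since $R$ does not depend on $N$, this is the required lower bound. \end{proof}

\end{document}
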